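\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\grad}{\nabla}
\DeclareMathOperator{\curl}{curl}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{Well-posedness for Vortex Rings and Filaments in the 3D Navier-Stokes Equations with Measure-valued Initial Vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the axisymmetric Navier-Stokes equations without swirl have a unique global solution for every initial vorticity that is a finite signed measure on the meridional half-plane. The solution map is locally Lipschitz in total variation. Uniqueness was known for a small atomic part or a single atom (Gallay and \v{S}ver\'ak \cite{GS15,GS19}) and for finitely many atoms of one sign (L\'evy and Liu \cite{LL}). We adapt the scheme by which Bedrossian and Masmoudi \cite{BM} treated large measures in the plane. It yields a local well-posedness theorem in $\R^3$, with no symmetry assumption, for vorticities that resemble straight filaments at small scales. This extends the local theorem of Bedrossian, Germain and Harrop-Griffiths \cite{BGH} from one smooth curve to families of $C^1$ curves weighted by an arbitrary finite measure. We also obtain global smooth solutions from all sufficiently small $C^1$ deformations of the axisymmetric data.
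\end{abstract}

\tableofcontents

\section{Introduction}
This paper concerns the Navier-Stokes equations in $\R^3$,
\begin{equation}\label{NS}
\partial_t u+\grad\cdot(u\otimes u)+\grad p=\Delta u,\qquad \grad\cdot u=0,
\end{equation}
when the initial vorticity is a large measure. The main case is that of axisymmetric flows without swirl, $u=u_re_r+u_ze_z$. Their vorticity is $\zeta e_\theta$, where $\zeta=\partial_zu_r-\partial_ru_z$ solves
\begin{equation}\label{AX}
\partial_t\zeta+\grad_*\cdot(u\zeta)=\partial_r^2\zeta+\partial_z^2\zeta+\partial_r\Big(\frac{\zeta}{r}\Big)\quad\text{in }\Omega=\{(r,z):r>0\},\qquad \zeta|_{r=0}=0,
\end{equation}
and $\grad_*\cdot f=\partial_rf_r+\partial_zf_z$. We give $\Omega$ the measure $dr\,dz$. The norm of $\zeta$ in $L^1(\Omega)$ is then invariant under the scaling of \eqref{NS} and non-increasing in time, so finite measures on $\Omega$ are the natural critical data. An atom represents a circular vortex filament, and its mass is the circulation.

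Global regularity for \eqref{AX} with smooth data goes back to Ladyzhenskaya \cite{Lad} and to Ukhovskii and Yudovich \cite{UY}. Feng and \v{S}ver\'ak \cite{FS} constructed a solution starting from one atom of any size. Gallay and \v{S}ver\'ak proved global well-posedness in $L^1(\Omega)$ and for measures with small atomic part \cite{GS15}, and later proved uniqueness for one atom of any size \cite{GS19}. L\'evy and Liu \cite{LL} treated positive combinations of finitely many atoms. These works leave the case of a general finite measure open. To our knowledge, uniqueness was not known even for two strong rings of opposite signs, or for one strong ring in a diffuse background.

Uniqueness for large critical data cannot be taken for granted. Following the scenario of Jia and \v{S}ver\'ak \cite{JS}, non-unique Leray solutions have been obtained with a force \cite{ABC} and, with computer assistance, without one \cite{HWY}. The recent preprint \cite{HQSZ} constructs an axisymmetric datum with a continuum of solutions bounded in the critical space $L^{3,\infty}$.

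In the plane the corresponding problem is settled. Gallay and Wayne \cite{GW} showed that the Oseen vortex is the only solution starting from a Dirac mass, and that the linearization around it has a spectral gap. Gallagher and Gallay \cite{GG} deduced uniqueness for every finite measure. Bedrossian and Masmoudi \cite{BM} recast the argument as a contraction mapping, which gives existence and Lipschitz dependence as well, and applied it to the Patlak-Keller-Segel system. For recent work on the half-plane with a no-slip wall see \cite{DG,Half}.

We use the central idea of \cite{BM}. Near each concentration of the data, the solution is modeled on a self-similar one. To control the linearization around the whole configuration, one needs spectral information only on each model separately. A contraction mapping then produces a solution, and a compactness and rigidity argument shows that every other solution lies in the ball where the contraction takes place.

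In three dimensions the model is the columnar Oseen vortex. Giga and Miyakawa \cite{GM} solved \eqref{NS} for vorticities that are small in a critical Morrey space of measures, which includes filaments of small circulation. Bedrossian, Germain and Harrop-Griffiths \cite{BGH} removed the smallness in two cases: globally in time near a straight filament, and locally in time for one smooth closed curve. Their solutions are unique in a neighborhood of an approximate solution; see also \cite{BG}.

Three difficulties separate our setting from that of \cite{BM}.
\begin{itemize}
\item[(a)] The concentrations are curves. The axis of the model changes from point to point, so the approximate solution is not a finite sum of exact ones.
\item[(b)] The linearization around an Oseen column contains vortex stretching, which destroys the skew-symmetry available in the plane.
\item[(c)] In \eqref{AX}, atoms of both signs may accumulate on the symmetry axis. There the equation is scale invariant and has no planar limit.
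\end{itemize}
For (a), we do not split the solution into pieces. We linearize around the heat flow of the data and invert the linearization by a blow-up argument, in the spirit of \cite{Simon}. Each blow-up sees one straight column. For (b), we use an observation from \cite{BGH}: a bounded range of frequencies along the column becomes invisible as $t\searrow0$. A second blow-up turns this into a reduction to the planar spectral gap. For (c), we show that vorticity within a distance $O(\sqrt t)$ of the axis loses a fixed fraction of its mass by time $2t$. Monotonicity of the $L^1$ norm then excludes concentration at the axis.

\subsection{Results}
Let $S(t)$ be the semigroup of the linear part of \eqref{AX}, so that $(S(t)\zeta)e_\theta=e^{t\Delta}(\zeta e_\theta)$. We use the solution class of \cite{GS19}.

\begin{definition}[Axisymmetric mild solution]\label{def:ax}
Let $\mu$ be a finite signed Borel measure on $\Omega$. We call $\zeta$ a \emph{mild solution} of \eqref{AX} on $(0,T)$ with data $\mu$ if:
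\begin{itemize}
\item[(i)] $\zeta\in C((0,T);L^1(\Omega)\cap L^\infty(\Omega))$ and $\sup_{0<t<T}\norm{\zeta(t)}_{L^1(\Omega)}<\infty$;
\item[(ii)] for $0<t_0<t<T$, with $u$ the Biot-Savart velocity of $\zeta e_\theta$,
\begin{equation}\label{axduh}
\zeta(t)=S(t-t_0)\zeta(t_0)-\int_{t_0}^tS(t-s)\grad_*\cdot(u\zeta)(s)\,ds;
\end{equation}
\item[(iii)] $\int_\Omega\zeta(t)\phi\,dr\,dz\to\int\phi\,d\mu$ as $t\searrow0$, for all $\phi\in C_c(\Omega)$.
\end{itemize}
\end{definition}

Our first result requires no sign, moment or smallness condition.

\begin{theorem}\label{thm:ax}
For every finite signed Borel measure $\mu$ on $\Omega$, equation \eqref{AX} has a mild solution on $(0,\infty)$ with data $\mu$, and $\norm{\zeta(t)}_{L^1(\Omega)}\le\norm\mu$. Every mild solution with data $\mu$ on an interval $(0,T)$ is a restriction of this one.
\end{theorem}

We deduce it from a theorem without symmetry. On $\R^3$ we use the Morrey norms
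\[
\norm f_{M^p}=\sup_{x\in\R^3,\ \rho>0}\Big(\frac1\rho\int_{B(x,\rho)}\abs f^p\Big)^{1/p}\quad(1\le p<\infty),\qquad M^\infty=L^\infty,
\]
which scale like the norms of $L^p(\R^2)$. The space $\M$ of \cite{GM} consists of the divergence-free vector measures with $\norm\omega_\M=\sup_{x,\rho}\rho^{-1}\abs\omega(B(x,\rho))<\infty$. For continuous fields on $(0,T]\times\R^3$ set
\[
[u]_{p,T}=\sup_{0<t\le T}t^{\frac12-\frac1p}\norm{u(t)}_{M^p}.
\]
Let $Y_T$ be the Banach space with norm $[u]_{\infty,T}$, and $X_T$ the one with norm $[u]_{4,T}+[u]_{\infty,T}$. For $T=\infty$ the time interval is $(0,\infty)$. Given $\omega_0\in\M$, let $u_0$ be its Biot-Savart velocity and let
\[
U(t)=e^{t\Delta}u_0,\qquad B(a,b)(t)=-\int_0^te^{(t-s)\Delta}\mathbb P\grad\cdot(a\otimes b)(s)\,ds,
\]
where $\mathbb P$ is the Leray projector. We call $U$ the \emph{heat flow} of $\omega_0$.

\begin{definition}[Mild solution]\label{def:mild}
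A \emph{mild solution} of \eqref{NS} on $(0,T]$ with data $\omega_0\in\M$ is a field $u\in X_T$ such that $u=U+B(u,u)$.
\end{definition}

For an oriented curve $\gamma$ with unit tangent $\tau$, write $[\gamma]=\tau\,\mathcal H^1|_\gamma$. A \emph{straight filament} is a measure $\alpha[\ell]$, where $\ell$ is a line and $\alpha\in\R$ may be zero. Rescalings of fields and of measures are defined by
\[
u^{x,\rho}(t,y)=\rho\,u(\rho^2t,x+\rho y),\qquad \jap{\omega^{x,\rho},\phi}=\frac1\rho\int\phi\Big(\frac{y-x}\rho\Big)\cdot d\omega(y).
\]
The next quantity is modeled on Tolsa's $\alpha$-numbers \cite{Tolsa}.

\begin{definition}[Flatness]
For $\omega\in\M$ let
\[
\beta_\omega(x,\rho)=\inf_\nu\sup_\phi\,\jap{\omega^{x,\rho}-\nu,\phi},
\]
where $\nu$ runs over straight filaments and $\phi$ over $1$-Lipschitz vector fields vanishing outside $B(0,1)$. We write $\omega\in\D(A,\epsilon,T)$ if $\norm\omega_\M\le A$ and $\beta_\omega(x,\rho)\le\epsilon$ for all $x$ and all $\rho\le\sqrt T/\epsilon$. We call $\omega$ \emph{filamentary} if $\sup_x\beta_\omega(x,\rho)\to0$ as $\rho\searrow0$.
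\end{definition}

The class $\D(A,\epsilon,T)$ grows when $\epsilon$ increases or $T$ decreases. A filamentary measure with $\norm\omega_\M\le A$ belongs to it for every $\epsilon$, once $T$ is small.

\begin{theorem}\label{thm:3d}
For every $A>0$ there are $\epsilon,\delta>0$ and $C_L<\infty$ such that the following holds for all $T\in(0,\infty)$ and $\omega_0\in\D(A,\epsilon,T)$.
\begin{itemize}
\item[(i)] There is a mild solution $u$ on $(0,T]$ with data $\omega_0$ and $\norm{u-U}_{X_T}\le\delta$. If $\omega_0$ is filamentary, then $\norm{u-U}_{X_{T'}}\to0$ as $T'\searrow0$.
\item[(ii)] Any mild solution $u'$ with data $\omega_0$ and $\limsup_{t\searrow0}\sqrt t\norm{u'(t)-U(t)}_\infty\le\delta$ agrees with $u$ wherever both are defined.
\item[(iii)] The solutions with data $\omega_0^1,\omega_0^2\in\D(A,\epsilon,T)$ satisfy $\norm{u^1-u^2}_{X_T}\le C_L\norm{\omega_0^1-\omega_0^2}_\M$.
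\end{itemize}
\end{theorem}

\begin{proposition}[Examples]\label{prop:ex}
Let $(\gamma_a)_{a\in P}$ be a Borel family of oriented embedded closed $C^1$ curves indexed by a Borel set $P\subset\R^2$. Suppose that $\norm{[\gamma_a]}_\M\le C_*$ and $\operatorname{dist}(\gamma_a,\gamma_b)\ge\abs{a-b}/C_*$ for all $a,b\in P$. Then for every finite signed measure $\mu$ on $P$, the measure $\omega=\int[\gamma_a]\,d\mu(a)$ is filamentary and $\norm\omega_\M\le C_*\norm\mu$.
\end{proposition}

This covers every $C^1$ knot or link with arbitrary circulations, and every closed $C^1$ vortex tube with an arbitrary finite measure as cross-section. Taking $P=\Omega$, the coaxial circles and $C_*=2\pi$, it covers the vorticity $\omega_\mu$ associated with a measure $\mu$ on $\Omega$.

The last result is global in time. For a $C^1$ diffeomorphism $\Phi$ of $\R^3$, the transported vorticity is defined by $\jap{\Phi_*\omega,\phi}=\int\phi(\Phi(y))\cdot D\Phi(y)\,d\omega(y)$.

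\begin{theorem}\label{thm:lip}
Let $\mu$ be a finite signed measure on $\Omega$, and let $\bar\zeta$, $\bar u$ be the solution from Theorem \ref{thm:ax}. There are $\eta>0$ and $C<\infty$, depending on $\mu$, with the following properties.
\begin{itemize}
\item[(i)] If $\Phi$ is $C^1$ with $\norm{\Phi-\mathrm{id}}_\infty+\norm{D\Phi-I}_\infty\le\eta$, and if $\norm{\omega_0-\Phi_*\omega_\mu}_\M\le\eta$, then Theorem \ref{thm:3d} applies to $\omega_0$. Its solution extends to a global smooth mild solution $u\in X_\infty$.
\item[(ii)] If $\norm{\omega_0-\omega_\mu}_\M\le\eta$, then $\norm{u-\bar u}_{X_\infty}\le C\norm{\omega_0-\omega_\mu}_\M$.
\item[(iii)] If $2\pi\norm{\mu'-\mu}\le\eta$, then the solution $\zeta'$ of \eqref{AX} with data $\mu'$ satisfies
\[
\sup_{t>0}\norm{\zeta'(t)-\bar\zeta(t)}_{L^1(\Omega)}\le C\norm{\mu'-\mu}.
\]
\end{itemize}
\end{theorem}

In particular, for any given circulation, every closed curve sufficiently $C^1$-close to a given circle launches a global smooth solution of \eqref{NS}.

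\begin{remark}
Uniqueness in Theorem \ref{thm:ax} is unconditional within Definition \ref{def:ax}. Uniqueness in Theorem \ref{thm:3d} is conditional, as it is in \cite{BGH}. We do not exclude non-symmetric mild solutions that remain far from the heat flow as $t\searrow0$. The constants $\epsilon$, $\delta$ and $\eta$ come from compactness and are not explicit.
\end{remark}

\subsubsection*{Notation and Conventions}
We write $f\lesssim g$ for $f\le Cg$, where $C$ may depend on bounds already fixed. The total variation of $\mu$ is $\norm\mu$, and $\jap x=(1+\abs x^2)^{1/2}$ for a point $x$. We omit $T$ from $[u]_{p,T}$ when it is clear. Weak convergence of measures on $\R^3$ is tested against $C_c(\R^3)$. Locally uniform convergence of fields refers to compact subsets of $(0,T]\times\R^3$.

\section{Preliminaries}
The Morrey norms satisfy H\"older's inequality and $\norm f_{M^q}\le\norm f_{M^p}^{p/q}\norm f_\infty^{1-p/q}$ for $p\le q$. Put $h^a_t(x)=(\abs x+\sqrt t)^{-a}$. The following estimate is classical; compare \cite{GM,Kato}.

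\begin{lemma}\label{lem:conv}
If $1\le p\le q\le\infty$ and $a>3-\frac2p+\frac2q$, then
\[
\norm{h_t^a*f}_{M^q}\lesssim t^{\frac{3-a}2-\frac1p+\frac1q}\norm f_{M^p}.
\]
For $p=1$, $f$ may be a measure.
\end{lemma}
\begin{proof}
The function $\mathbf 1_{B(0,\rho)}*\abs f$ is bounded by $C\rho^3\norm f_{M^p}$ in $M^p$ and by $C\rho^{3-2/p}\norm f_{M^p}$ in $L^\infty$. Interpolate, multiply by $\rho^{-a}$, and sum over $\rho=2^j\sqrt t$, $j\ge0$.
\end{proof}

We have $U(t)=K_t*\omega_0$ for a smooth kernel with $\abs{K_t}\lesssim h_t^2$ and $\abs{\grad K_t}\lesssim h_t^3$. The operator $e^{t\Delta}\mathbb P\grad\cdot$ is convolution with a kernel $O_t$ satisfying $\abs{O_t}\lesssim h_t^4$; see \cite[Chapter 11]{LR}. Lemma \ref{lem:conv} therefore gives, with constants independent of $T$,
\begin{gather}
\norm U_{X_\infty}\lesssim\norm{\omega_0}_\M,\label{heat}\\
\norm{B(a,b)}_{X_T}\le C_0\min\big([a]_4[b]_\infty,\ [a]_\infty[b]_4\big),\label{bil}\\
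[B(a,b)]_2\lesssim[a]_4[b]_4.\label{bil2}
\end{gather}
For \eqref{bil}, note that $\norm{a\otimes b}_{M^4}=O(s^{-3/4})$, and that $O_{t-s}$ costs $(t-s)^{-1/2}$ from $M^4$ to $M^4$ and $(t-s)^{-3/4}$ from $M^4$ to $L^\infty$. For \eqref{bil2}, use $\norm{a\otimes b}_{M^2}=O(s^{-1/2})$.

If $\phi\in C_c^\infty$ and $s\le1$, then $\abs{O_s*\phi}\lesssim_\phi\jap x^{-4}$. Hence $\abs{\int B(u,u)(t)\cdot\phi}\lesssim_\phi\sqrt t\,[u]_4^2$ for $t\le1$, and a mild solution satisfies
\begin{equation}\label{trace}
\curl u(t)\to\omega_0\quad\text{in distributions as }t\searrow0.
\end{equation}

\begin{lemma}[Compactness]\label{lem:cpt}
Fix $T<\infty$.
\begin{itemize}
\item[(i)] Let $a_n$ be bounded in $X_T$ and $b_n$ in $Y_T$. Then $B(a_n,b_n)$ is equicontinuous on compact sets. If $a_n\to a$ and $b_n\to b$ locally uniformly, then $B(a_n,b_n)\to B(a,b)$ locally uniformly. The same holds for $B(b_n,a_n)$.
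\item[(ii)] A bounded sequence in $\M$ has a weakly convergent subsequence. If $\omega_n$ is bounded in $\M$ and converges weakly to $\omega$, then the heat flows converge locally uniformly and $\beta_{\omega_n}(x,\rho)\to\beta_\omega(x,\rho)$. In particular, $\D(A,\epsilon,T)$ is weakly closed.
\item[(iii)] Mild solutions bounded in $X_T$, with data bounded in $\M$, converge locally uniformly along a subsequence to a mild solution. Its data is the weak limit of the data.
\end{itemize}
\end{lemma}
\begin{proof}
(i) For $s_0\le t/2$, the times $s<s_0$ contribute at most $Cs_0^{1/4}t^{-3/4}$ to $B(a_n,b_n)(t,x)$. For $s\ge s_0$ the tensors $a_n\otimes b_n$ are uniformly bounded, and they are convolved with the fixed kernel $O\in L^1((0,T)\times\R^3)$. Continuity of translations in $L^1$ and dominated convergence give the claims.

(ii) Use weak compactness of Radon measures and the tail bound $\int_{\abs y>R}\abs y^{-2}d\abs{\omega_n}\lesssim R^{-1}$. The test functions in the definition of $\beta$ form a compact set in the uniform norm.

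(iii) This follows from (i) and (ii).
\end{proof}

The heat flow of $[\R e_3]$ is
\[
\Theta(t,x)=\frac{(-x_2,x_1,0)}{2\pi\abs{x'}^2}\Big(1-e^{-\abs{x'}^2/4t}\Big),\qquad x'=(x_1,x_2).
\]
Its vorticity is $ge_3$, with $g=(4\pi t)^{-1}e^{-\abs{x'}^2/4t}$. An \emph{Oseen column} is the heat flow of a straight filament, that is, a rigid motion of some $\alpha\Theta$. Since $\grad\cdot(\Theta\otimes\Theta)$ is the gradient of a bounded function, every Oseen column $\Theta_*$ satisfies $B(\Theta_*,\Theta_*)=0$.

\begin{lemma}[Blow-up limits]\label{lem:blow}
If $\omega_n\in\D(A,\epsilon_n,1)$ and $\epsilon_n\to0$, then a subsequence converges weakly to a straight filament, and its heat flows converge locally uniformly to an Oseen column.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:cpt}(ii), a weak limit $\omega$ has $\beta_\omega(0,R)=0$ for every $R$. Suppose $\omega\ne0$, and take $R$ so large that $\omega$ does not vanish in $B(0,R/2)$. There are straight filaments $\nu_k$ with $\jap{\nu_k-\omega,\phi}\to0$, uniformly over $1$-Lipschitz $\phi$ vanishing outside $B(0,R)$. For large $k$ their lines meet $B(0,R/2)$. Testing with $(R-\abs y)_+$ times the direction of $\nu_k$ shows that their circulations are bounded. A subsequence therefore converges to a straight filament that equals $\omega$ in $B(0,R)$. This filament is independent of $R$.
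\end{proof}

Bounded mild solutions starting at a positive time are unique, by Gr\"onwall's inequality with the kernel $(t-s)^{-1/2}$. They are also smooth, and $\norm{\grad^ku(t)}_\infty\lesssim t^{-(k+1)/2}$ with constants depending on $k$ and $[u]_\infty$; see \cite[Section 4]{KNSS}. We need a linear version of this smoothing.

\begin{lemma}\label{lem:smooth}
Suppose that $v$ is bounded on $[t/2,t]\times\R^3$ and that, for $t'\in[t/2,t]$,
\[
v(t')=e^{(t'-t/2)\Delta}v(t/2)-\int_{t/2}^{t'}O_{t'-s}*(a\otimes v+v\otimes b)(s)\,ds,
\]
where $\sqrt s(\abs a+\abs b)+s(\abs{\grad a}+\abs{\grad b})\le C'$. Then $\norm{\grad v(t)}_{M^p}\lesssim_{C'}t^{-1/2}\norm{v(t/2)}_{M^p}$ for $1\le p\le\infty$.
\end{lemma}
\begin{proof}
Rescale to $t=2$. Put the derivative on $a\otimes v+v\otimes b$ and use $\norm{O_s}_{L^1}\lesssim s^{-1/2}$. The Neumann series of this Volterra equation then converges in the norm $\sup_{t'}(\norm{v(t')}_{M^p}+\sqrt{t'-1}\norm{\grad v(t')}_{M^p})$. It also converges uniformly to $v$.
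\end{proof}

The facts we quote about \eqref{AX} are the following.

\begin{proposition}[Gallay and \v{S}ver\'ak \cite{GS15}]\label{prop:GS}
All norms below are taken on $\Omega$.
\begin{itemize}
\item[(i)] The Biot-Savart velocity of $\zeta e_\theta$ satisfies $\norm u_{L^4}\lesssim\norm\zeta_{L^{4/3}}$ and $\norm u_{L^\infty}^2\lesssim\norm\zeta_{L^1}\norm\zeta_{L^\infty}$.
\item[(ii)] $\norm{S(t)\mu}_{L^1}\lesssim\norm\mu$ and $\norm{S(t)\grad_*\cdot f}_{L^1}\lesssim t^{-1/2}\norm f_{L^1}$.
\item[(iii)] For $\zeta_0\in L^1$, equation \eqref{AX} has a unique global mild solution in $C([0,\infty);L^1)\cap C((0,\infty);L^\infty)$. The norm $\norm{\zeta(t)}_{L^1}$ is non-increasing and tends to $0$ as $t\to\infty$. If $\norm{\zeta_0}_{L^1}\le m$, then $t\norm{\zeta(t)}_{L^\infty}\le C(m)$ for all $t>0$.
\end{itemize}
\end{proposition}

A circle meets a ball of radius $\rho$ in length at most $2\pi\rho$. So if $\abs f$ is axisymmetric, then
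\begin{equation}\label{embed}
\norm f_{M^p}\lesssim\norm f_{L^p(\Omega)}.
\end{equation}

\subsection{Outline for the proofs of Theorems \ref{thm:ax} and \ref{thm:3d}}
Write $u=U+w$ and $L_Uv=B(U,v)+B(v,U)$. The integral equation becomes
\begin{equation}\label{weq}
(I-L_U)w=B(U,U)+B(w,w).
\end{equation}
Neither $U$ nor $L_U$ is small. However, $B(U,U)$ is small, because it vanishes on every blow-up limit, and $I-L_U$ is invertible, because its blow-up limits have no kernel. A contraction mapping then proves Theorem \ref{thm:3d}. To obtain Theorem \ref{thm:ax} we must place an arbitrary axisymmetric solution in the uniqueness class. This is done by the next proposition, which plays the role of the equivalence of formulations in \cite{BM}.

\begin{proposition}[Behavior at the initial time]\label{prop:equiv}
Let $\zeta$ be a mild solution of \eqref{AX} on $(0,T)$ with data $\mu$. For every $T'<T$, its velocity $u$ is a mild solution of \eqref{NS} on $(0,T']$ with data $\omega_\mu$. Moreover $\sqrt t\norm{u(t)-U(t)}_\infty\to0$ as $t\searrow0$.
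\end{proposition}

Section \ref{sec:lin} states the linear results, which are proved in Appendix \ref{apx}. Theorems \ref{thm:ax} and \ref{thm:3d}(i),(ii) are proved in Section \ref{sec:exist}. The stability statements are proved in Section \ref{sec:lip}.

\subsection{Requisite Linear Estimates}\label{sec:lin}
We quote two facts about the planar Oseen vortex. Let $L^2(m)=\{W:\jap\xi^mW\in L^2(\R^2)\}$, and regard $G=g(1,\cdot)$ and $v^G=\Theta(1,\cdot)$ as functions on $\R^2$.

\begin{proposition}[Gallay and Wayne \cite{GW}; see also \cite{GG}]\label{prop:GW}
Let $\alpha\in\R$.
\begin{itemize}
\item[(i)] Let $w\in C((0,T);L^1(\R^2)\cap L^\infty(\R^2))$ solve the planar Navier-Stokes vorticity equation. If $w$ is bounded in $L^1$ and $w(t)$ converges weakly to $\alpha\delta_0$ as $t\searrow0$, then $w=\alpha g$.
\item[(ii)] Let $m>2$. The equation
\begin{equation}\label{linss}
\partial_\tau W+\alpha\big(v^G\cdot\grad W+v^W\cdot\grad G\big)=\Delta W+\tfrac12\grad\cdot(\xi W),
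\end{equation}
where $v^W$ is the planar Biot-Savart velocity of $W$, generates a semigroup $\mathcal T_\alpha(\tau)$ on $L^2(m)$. There are $C,\nu>0$ such that $\norm{\mathcal T_\alpha(\tau)W}_{L^2(m)}\le Ce^{-\nu\tau}\norm W_{L^2(m)}$ whenever $\int W=0$.
\end{itemize}
\end{proposition}

From (ii) we derive a Liouville theorem in three dimensions. It assumes no spatial decay.

\begin{proposition}\label{prop:liou}
Let $\Theta_*$ be an Oseen column. If $v\in Y_1$ and $v=L_{\Theta_*}v$, then $v=0$.
\end{proposition}

\begin{proposition}\label{prop:inv}
For every $A$ there are $\epsilon_1>0$ and $C_1\ge2$ such that, for all $T\in(0,\infty)$ and $\omega_0\in\D(A,\epsilon_1,T)$, the operator $I-L_U$ is invertible on $X_T$ and its inverse has norm at most $C_1$.
\end{proposition}

\section{Existence and Uniqueness: Proof of Theorems \ref{thm:ax} and \ref{thm:3d}}\label{sec:exist}

\subsection{Contraction Mapping}
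\begin{lemma}\label{lem:res}
For all $A,\sigma>0$ there is $\epsilon>0$ such that $\norm{B(U,U)}_{X_T}\le\sigma$ for all $T$ and all $\omega_0\in\D(A,\epsilon,T)$.
\end{lemma}
\begin{proof}
By \eqref{heat}, \eqref{bil2} and interpolation, $[B(U,U)]_4\lesssim A\,[B(U,U)]_\infty^{1/2}$. It therefore suffices to make $[B(U,U)]_\infty$ small. If this were impossible, there would be $\omega_n\in\D(A,1/n,T_n)$, $t_n\le T_n$ and $x_n$ with
\[
\sqrt{t_n}\abs{B(U_n,U_n)(t_n,x_n)}\ge c>0.
\]
Replacing $\omega_n$ by $\omega_n^{x_n,\sqrt{t_n}}\in\D(A,1/n,1)$, we may assume $(t_n,x_n)=(1,0)$. By Lemmas \ref{lem:blow} and \ref{lem:cpt}(i), a subsequence of $B(U_n,U_n)(1,0)$ tends to $B(\Theta_*,\Theta_*)(1,0)=0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3d}(i),(ii)]
Set $\delta=(8C_0C_1)^{-1}$. Choose $\epsilon\le\epsilon_1$ so that Lemma \ref{lem:res} gives $C_1\norm{B(U,U)}_{X_T}\le\delta/2$. By Proposition \ref{prop:inv} and \eqref{bil}, the map
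\[
w\mapsto(I-L_U)^{-1}\big(B(U,U)+B(w,w)\big)
\]
preserves the closed ball of radius $\delta$ in $X_T$ and has Lipschitz constant at most $1/4$ there. Its fixed point $w$ solves \eqref{weq}. Proposition \ref{prop:inv} also applies on each $(0,T']$ with $T'\le T$, so
\[
\norm w_{X_{T'}}\le2C_1\norm{B(U,U)}_{X_{T'}}.
\]
For filamentary data the right side tends to $0$ with $T'$, by Lemma \ref{lem:res}. This proves (i).

For (ii), let $w'=u'-U$ and choose $T'\le T$ with $[w']_{\infty,T'}\le2\delta$. The difference $v=w-w'$ solves $(I-L_U)v=B(w,v)+B(v,w')$. Using \eqref{bil} with the $M^4$ norm on $v$, we find
\[
\norm v_{X_{T'}}\le3C_0C_1\delta\norm v_{X_{T'}}=\tfrac38\norm v_{X_{T'}}.
\]
So $v=0$ on $(0,T']$, and $v=0$ afterwards by uniqueness of bounded mild solutions.
\end{proof}

\subsection{Proof of Proposition \ref{prop:ex}}
The norm bound is immediate. Fix $\sigma>0$ and write $\mu=\sum_{i=1}^N\alpha_i\delta_{a_i}+\mu_0$, where every atom of $\abs{\mu_0}$ has mass less than $\sigma$. There is $d>0$ such that $\abs{\mu_0}(E)<\sigma$ for every Borel set $E$ of diameter at most $d$. Otherwise sets of shrinking diameter and mass at least $\sigma$ would accumulate at a point, since $\abs{\mu_0}$ is finite, and that point would carry mass at least $\sigma$. Decrease $d$ below the mutual distances of the $a_i$.

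The parameters of the curves meeting $B(x,\rho)$ form a set of diameter at most $2C_*\rho$. If $2C_*\rho\le d$, this set contains at most one $a_i$, and so
\[
\beta_\omega(x,\rho)\le C_*\sigma+\max_{i\le N}\abs{\alpha_i}\,\beta_{[\gamma_{a_i}]}(x,\rho).
\]
For small $\rho$, a fixed embedded closed $C^1$ curve meets $B(x,\rho)$ inside a single arc of length $O(\rho)$. On that arc the tangent varies by $o(1)$, uniformly in $x$. Comparison with a tangent line shows that the last term tends to $0$ uniformly in $x$. Since $\sigma$ is arbitrary, $\omega$ is filamentary. \qed

\subsection{Proof of Proposition \ref{prop:equiv}}
Let $m=\sup_t\norm{\zeta(t)}_{L^1(\Omega)}$. Apply Proposition \ref{prop:GS}(iii) from time $t_0$ and let $t_0\searrow0$. Together with part (i) of that proposition, this gives
\begin{equation}\label{apriori}
t\norm{\zeta(t)}_\infty+t^{1/2}\norm{u(t)}_\infty+t^{1/4}\norm{u(t)}_{L^4(\Omega)}\le C(m).
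\end{equation}
By \eqref{embed}, $u\in X_{T'}$ and $\zeta(t)e_\theta$ is bounded in $\M$. We have
\begin{equation}\label{restart}
u(t)=e^{(t-t_0)\Delta}u(t_0)-\int_{t_0}^tO_{t-s}*(u\otimes u)(s)\,ds.
\end{equation}
Indeed, both sides are divergence-free, and they have the same curl by \eqref{axduh}. Their difference is therefore harmonic, and it vanishes because it lies in $M^4$.

For a vector field $\phi\in C_c(\R^3)$, the function $r\int_0^{2\pi}\phi\cdot e_\theta\,d\theta$ belongs to $C_0(\Omega)$. Hence $\zeta(t_0)e_\theta\to\omega_\mu$ weakly as $t_0\searrow0$. By Lemma \ref{lem:cpt}(ii) we may let $t_0\searrow0$ in \eqref{restart}, which gives $u=U+B(u,u)$.

Next we exclude concentration at the axis. This issue was first treated in \cite{GS19}, by means of the adjoint equation. An explicit barrier for that equation is enough here.

\begin{lemma}\label{lem:axis}
For every $R>0$ there is $C=C(R,m)$ such that, if $2t<T$,
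\[
\int_{r<R\sqrt t}\abs{\zeta(t)}\,dr\,dz\le C\big(\norm{\zeta(t)}_{L^1(\Omega)}-\norm{\zeta(2t)}_{L^1(\Omega)}\big).
\]
In particular, the left side tends to $0$ as $t\searrow0$.
\end{lemma}
\begin{proof}
Rescale to $t=1$. By \eqref{apriori}, $\abs u\le\kappa=\kappa(m)$ for times $s\in[1,2]$. Choose an integer $N\ge3$ with $N-1\ge2R(2R+\kappa)$, and put
\[
h(y)=\tfrac12\Big(1-\frac y{2R}\Big)_+^N,\qquad \phi(s,r)=1-h\big(r+2R(s-1)\big).
\]
On $[0,\infty)$ we have $h'\le0$ and $h''\ge(2R+\kappa)\abs{h'}$. On functions independent of $z$, the adjoint operator of \eqref{AX} is $\mathcal A=\partial_s+u_r\partial_r+\partial_r^2-r^{-1}\partial_r$. Thus
\[
\mathcal A\phi\le(2R+\kappa)\abs{h'}-h''\le0.
\]
Let $\chi=1-e^{-r/\sigma}$. Since $\phi\ge1/2$ and $\partial_r\phi$ is bounded, for small $\sigma>0$ we also have
\[
\mathcal A(\phi\chi)\le\chi'\big(\phi\,(\kappa-\sigma^{-1})+2\partial_r\phi\big)\le0.
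\]

By Kato's inequality, $\abs\zeta$ is a subsolution of \eqref{AX}. Test it against $\phi\chi$. No term arises on the axis, because $\phi\chi$ and $\zeta$ are both locally $O(r)$. A cut-off at infinity can be removed, because $u$ is bounded and $\zeta$ is integrable. Hence $\int\phi\chi\abs\zeta$ is non-increasing on $[1,2]$. Now $\phi(2,\cdot)=1$ and $\phi(1,\cdot)\le1$, with $\phi(1,r)\le1-2^{-N-1}$ for $r\le R$. Letting $\sigma\searrow0$ gives
\[
\norm{\zeta(2)}_{L^1(\Omega)}\le\norm{\zeta(1)}_{L^1(\Omega)}-2^{-N-1}\int_{r<R}\abs{\zeta(1)}\,dr\,dz.
\]
The last assertion holds because $\norm{\zeta(t)}_{L^1(\Omega)}$ is monotone and bounded.
\end{proof}

Suppose now that $\sqrt{t_n}\abs{u-U}(t_n,x_n)\ge c>0$ for some $t_n\to0$ and $x_n\in\R^3$. By symmetry we may take $x_n=(r_n,0,z_n)$ with $r_n\ge0$. Set $\lambda_n=\sqrt{t_n}$, $u_n=u^{x_n,\lambda_n}$ and $U_n=U^{x_n,\lambda_n}$. Then
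\begin{equation}\label{gap}
\abs{u_n(1,0)-U_n(1,0)}\ge c.
\end{equation}
After passing to a subsequence there are two cases.

\emph{Case 1: $r_n/\lambda_n$ is bounded.} The vorticities $\curl u_n(1)$ are bounded in $\M\cap L^\infty$. By Lemma \ref{lem:axis} they tend to $0$ in $L^1_{\rm loc}(\R^3)$, so the Biot-Savart law gives $u_n(1,0)\to0$. Since $\mu$ is a finite measure on the open half-plane, $\abs\mu(\{r<R\lambda_n\})\to0$ for every $R$. The rescaled data therefore tend weakly to $0$, and $U_n(1,0)\to0$. This contradicts \eqref{gap}.

\emph{Case 2: $r_n/\lambda_n\to\infty$.} By Proposition \ref{prop:ex}, the rescaled data lie in $\D(2\pi\norm\mu,\epsilon_n,1)$ with $\epsilon_n\to0$. By Lemmas \ref{lem:cpt}(iii) and \ref{lem:blow}, along a subsequence $U_n\to\Theta_*$ and $u_n\to u_*$. Here $u_*$ is a mild solution whose data is a straight filament with heat flow $\Theta_*$. All spatial derivatives of $u_n$ converge locally uniformly as well.

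The field $u_n$ is axisymmetric without swirl about an axis whose distance from the origin tends to infinity. Hence $u_*$ is independent of $y_2$ and has no $e_2$ component, so it is a planar solution. By Fatou's lemma and \eqref{apriori}, its scalar vorticity $\zeta_*$ satisfies $\norm{\zeta_*(t)}_{L^1(\R^2)}\le m$ and $\abs{\zeta_*}\le C/t$. The velocity lies in $L^4(\R^2)$, so it is given by the planar Biot-Savart law. Since $\zeta_*$ solves an advection-diffusion equation with smooth bounded drift for $t>0$, it is continuous in time with values in $L^1\cap L^\infty$.

By \eqref{trace}, the limiting filament is zero or parallel to $e_2$, and $\zeta_*(t)$ converges weakly to a multiple of a Dirac mass as $t\searrow0$. Proposition \ref{prop:GW}(i) gives $u_*=\Theta_*$, which again contradicts \eqref{gap}. \qed

\subsection{Final Step of Theorem \ref{thm:ax}}
\emph{Uniqueness.} By Proposition \ref{prop:ex}, Theorem \ref{thm:3d} applies to $\omega_\mu$ on a short time interval. By Proposition \ref{prop:equiv} and Theorem \ref{thm:3d}(ii), any two mild solutions of \eqref{AX} with data $\mu$ agree for small times. They agree for later times by uniqueness of bounded mild solutions.

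\emph{Existence.} We argue by approximation, as in \cite{FS}. Choose $\mu_n\in L^1(\Omega)$ with $\norm{\mu_n}\le\norm\mu$ and $\mu_n\to\mu$ against $C_0(\Omega)$. Let $u_n$ be the velocities of the global solutions from Proposition \ref{prop:GS}(iii). By Proposition \ref{prop:equiv} and \eqref{apriori}, they are mild solutions of \eqref{NS} and are bounded in $X_\infty$. Lemma \ref{lem:cpt}(iii) and a diagonal argument give a global mild solution $u$ with data $\omega_\mu$. It is axisymmetric without swirl, and its vorticity $\zeta e_\theta$ satisfies $\norm{\zeta(t)}_{L^1(\Omega)}\le\norm\mu$ and $\norm{\zeta(t)}_\infty\le C/t$.

For $t_0>0$, the field $u(t_0)$ lies in $M^4$, so it is the Biot-Savart velocity of $\zeta(t_0)e_\theta$. By uniqueness of bounded mild solutions, $\zeta$ agrees for $t\ge t_0$ with the solution of Proposition \ref{prop:GS}(iii) starting from $\zeta(t_0)$. This gives (i) and (ii) of Definition \ref{def:ax}. Property (iii) follows from \eqref{trace}, tested with $\phi e_\theta/(2\pi r)$ for $\phi\in C_c^\infty(\Omega)$, and from the $L^1$ bound. \qed

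\section{Lipschitz Dependence and Global Stability}\label{sec:lip}

\subsection{Proof of Theorem \ref{thm:3d}(iii)}
Write $u^j=U^j+w^j$, $V=U^1-U^2$ and $v=u^1-u^2$. Then
\[
(I-L_{U^1})v=V+B(w^1,v)+B(v,w^2-V).
\]
If $\norm V_{X_T}\le\delta$, then Proposition \ref{prop:inv} and \eqref{bil} give $\norm v_{X_T}\le C_1\norm V_{X_T}+\frac38\norm v_{X_T}$. If $\norm V_{X_T}>\delta$, then $\norm v_{X_T}\le\norm V_{X_T}+2\delta\le3\norm V_{X_T}$. In both cases $\norm v_{X_T}\le2C_1\norm V_{X_T}$, and \eqref{heat} completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:lip}}
\emph{Step 1: a common interval of existence.} Let $\eta\le1/2$. Then $\Phi$ is a diffeomorphism, $\Phi_*\omega_\mu$ is divergence-free, and $\norm{\Phi_*\omega_\mu}_\M\le3\norm{\omega_\mu}_\M$. Put $A=6\pi\norm\mu+1$ and take $\epsilon,\delta$ from Theorem \ref{thm:3d}. Since $\abs{\Phi(y)-\Phi(x)-(y-x)}\le\eta\abs{y-x}$, the definition of $\beta$ gives
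\[
\beta_{\omega_0}(\Phi(x),\rho)\le\beta_{\omega_\mu}(x,\rho)+CA\eta.
\]
Fix $T$ such that $\omega_\mu\in\D(A,\epsilon/2,T)$. For small $\eta$ we then have $\omega_0\in\D(A,\epsilon,T)$. Let $u$ be the corresponding solution on $(0,T]$. By Proposition \ref{prop:equiv}, $\bar u$ is the solution of Theorem \ref{thm:3d} with data $\omega_\mu$.

Let $v=u-\bar u$, and let $V$ be the difference of the two heat flows. For $t\ge\eta^2$, the bounds on $K_t$ and $\grad K_t$ give
\[
\abs{V(t)}\lesssim\eta(1+t^{-1/2})\,h_t^2*\abs{\omega_\mu}+h_t^2*\abs{\omega_0-\Phi_*\omega_\mu}.
\]
By Lemma \ref{lem:conv}, for $s_0\ge\eta^2$,
\begin{equation}\label{Vsmall}
\sup_{t\ge s_0}\big(t^{1/4}\norm{V(t)}_{M^4}+t^{1/2}\norm{V(t)}_\infty\big)\lesssim\eta\,(1+s_0^{-1/2}).
\end{equation}

\emph{Step 2: closeness at positive times.} We claim that for each $s_0\in(0,T)$,
\begin{equation}\label{vsmall}
\sup_{s_0\le s\le T}\norm{v(s)}_\infty\to0\quad\text{as }\eta\to0,
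\end{equation}
uniformly over admissible $\Phi$ and $\omega_0$. Otherwise there are $\eta_n\to0$ and points $(s_n,x_n)$ with $s_n\in[s_0,T]$ and $\abs{v_n(s_n,x_n)}\ge c>0$. Translate by $x_n$ and apply Lemma \ref{lem:cpt} to both sequences of solutions. The two limits are mild solutions with data in $\D(A,\epsilon,T)$, and each is within $\delta$ of its heat flow in $Y_T$. By \eqref{Vsmall} their heat flows agree, and hence so do their data. The limits are then equal by Theorem \ref{thm:3d}(ii), which is a contradiction.

\emph{Step 3: continuation.} Let $Z$ be the space of continuous fields on $[T,\infty)\times\R^3$ with norm $\sup_{t\ge T}(t^{1/4}\norm\cdot_{M^4}+t^{1/2}\norm\cdot_\infty)$. Define $B^T$ and $L^T_{\bar u}$ as before, but with the time integral starting at $T$. The estimate \eqref{bil} holds for $B^T$ on $Z$. Extending $u$ amounts to solving
\begin{equation}\label{cont}
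(I-L^T_{\bar u})v=F+B^T(v,v),\qquad F(t)=V(t)-\int_0^TO_{t-s}*(u\otimes v+v\otimes\bar u)(s)\,ds.
\end{equation}

We have $\bar u\in X_\infty$ by \eqref{apriori}, and $\sqrt t\norm{\bar u(t)}_\infty\to0$ as $t\to\infty$ by Proposition \ref{prop:GS}. Choose $T_1\ge T$ such that $2C_0\sqrt t\norm{\bar u(t)}_\infty\le1/2$ for $t\ge T_1$. On $[T,T_1]$, the operator $L^T_{\bar u}$ is a Volterra operator on $M^4\cap L^\infty$ with kernel $O((t-s)^{-1/2})$, so its Neumann series converges. On $[T_1,\infty)$, the earlier times contribute a bounded source, and the remaining operator has norm at most $1/2$. Hence $I-L_{\bar u}^T$ is invertible on $Z$. By contraction, \eqref{cont} has a solution with $\norm v_Z\lesssim\norm F_Z$ whenever $\norm F_Z$ is small.

Split the integral in $F$ at $s_0\le T/2$. Since $u$ and $\bar u$ are uniformly bounded in $X_T$,
\[
\norm F_Z\lesssim\norm V_Z+(s_0/T)^{1/4}+\sup_{s_0\le s\le T}\sqrt s\norm{v(s)}_\infty.
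\]
By \eqref{Vsmall} and \eqref{vsmall}, this is small if we choose first $s_0$ and then $\eta$ small. This proves (i).

If $\Phi=\mathrm{id}$, then \eqref{heat}, \eqref{bil} and Theorem \ref{thm:3d}(iii) give $\norm v_{X_T}+\norm F_Z\lesssim\norm{\omega_0-\omega_\mu}_\M$. This proves (ii).

\emph{Step 4: the vorticity.} Let $u'$ be the velocity of $\zeta'$. By Proposition \ref{prop:equiv} and Theorem \ref{thm:3d}(ii), it is the solution in (ii) with data $\omega_{\mu'}$. Put $d=\norm{\mu'-\mu}$, $v=u'-\bar u$ and $f=\zeta'-\bar\zeta$. By (ii) and Lemma \ref{lem:smooth},
\[
t^{1/2}\norm{v(t)}_\infty+t\norm{f(t)}_\infty\lesssim d\qquad\text{for all }t>0.
\]
Let $E=\sup_{t>0}\norm{f(t)}_{L^1(\Omega)}$, which is finite. Interpolation gives $\norm{f(s)}_{L^{4/3}(\Omega)}\lesssim E^{3/4}(d/s)^{1/4}$. With \eqref{apriori}, we obtain
\[
\norm{(\bar uf+v\zeta')(s)}_{L^1(\Omega)}\lesssim s^{-1/2}\big(E^{3/4}d^{1/4}+d\big).
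\]
Letting $t_0\searrow0$ in \eqref{axduh} for both solutions gives
\[
f(t)=S(t)(\mu'-\mu)-\int_0^tS(t-s)\grad_*\cdot(\bar uf+v\zeta')(s)\,ds.
\]
Proposition \ref{prop:GS}(ii) now yields $E\lesssim d+E^{3/4}d^{1/4}$, and therefore $E\lesssim d$. This proves (iii). \qed

\appendix
\section{Appendix: Linear Estimates}\label{apx}

\subsection{Proof of Proposition \ref{prop:liou}}
After a rigid motion we may assume $\Theta_*=\alpha\Theta$.

\subsubsection{Solutions independent of $x_3$}
For functions independent of $x_3$, the $M^p$ norm is equivalent to the $L^p(\R^2)$ norm. On such functions $\mathbb P$ acts as the planar Leray projector on the first two components and as the identity on the third. We work on $\R^2$ and write $v=(v',v_3)$.

By \eqref{bil}, $\norm{v(s)}_{L^4}\lesssim s^{-1/4}$. Since $\norm{\Theta(s)}_{L^{12/5}}\lesssim s^{-1/12}$, we have $\norm{(\Theta\otimes v)(s)}_{L^{3/2}}\lesssim s^{-1/3}$. The equation and Lemma \ref{lem:smooth} then give
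\begin{equation}\label{low}
\norm{v(t)}_{L^{3/2}}\lesssim t^{1/6},\qquad \norm{\grad v(t)}_{L^{3/2}}\lesssim t^{-1/3}.
\end{equation}
The third component solves $\partial_tv_3+\alpha\Theta\cdot\grad v_3=\Delta v_3$, so its $L^{3/2}$ norm is non-increasing. By \eqref{low}, $v_3=0$.

The vorticity $w=\curl v'$ solves $\partial_tw+\alpha\grad\cdot(\Theta w+v'g)=\Delta w$. By \eqref{low}, $e^{(t-t_0)\Delta}w(t_0)\to0$ as $t_0\searrow0$, and $\norm{(\Theta w+v'g)(s)}_{L^{3/2}}\lesssim s^{-5/6}$. Hence
\begin{equation}\label{wduh}
w(t)=-\alpha\int_0^te^{(t-s)\Delta}\grad\cdot(\Theta w+v'g)(s)\,ds.
\end{equation}

We show by induction that
\[
N_k=\sup_{0<t\le1}t^{1/3}\big\|\jap{x/\sqrt t}^kw(t)\big\|_{L^{3/2}}
\]
is finite for every $k\ge0$. The case $k=0$ is \eqref{low}. Suppose $N_k<\infty$. We have $\abs{\Theta(s,y)}\lesssim s^{-1/2}\jap{y/\sqrt s}^{-1}$ and $\abs{v'}\lesssim s^{-1/2}$, and $g$ is Gaussian. Therefore
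\[
\big\|\jap{y/\sqrt s}^{k+1}(\Theta w+v'g)(s)\big\|_{L^{3/2}}\lesssim s^{-5/6}.
\]
For $0<s<t$ we have $\jap{x/\sqrt t}\le2\jap{(x-y)/\sqrt{t-s}}\jap{y/\sqrt s}$. Young's inequality in \eqref{wduh} now gives, for $q=3/2$ and $q=2$,
\[
\big\|\jap{x/\sqrt t}^{k+1}w(t)\big\|_{L^q}\lesssim\int_0^t(t-s)^{\frac1q-\frac76}s^{-\frac56}\,ds\lesssim t^{\frac1q-1}.
\]
The case $q=3/2$ closes the induction. The case $q=2$ shows that $W(\tau,\xi)=e^\tau w(e^\tau,e^{\tau/2}\xi)$ is bounded in $L^2(3)$ for $\tau\le0$.

By \eqref{wduh}, $W$ has mean zero. Since $v'$ is divergence-free and lies in $L^4$, it is the Biot-Savart velocity of $w$. So $W$ solves \eqref{linss}, and Proposition \ref{prop:GW}(ii) gives $\norm{W(\tau)}_{L^2(3)}\lesssim e^{-\nu(\tau-\tau_0)}$ for all $\tau_0<\tau\le0$. Letting $\tau_0\to-\infty$, we conclude that $w=0$, and hence $v=0$.

\subsubsection{General solutions}
Let $\varphi$ be a Schwartz function on $\R$ with integral $1$ whose Fourier transform is supported in $[-1,1]$. Let $v^N$ be the convolution of $v$ in $x_3$ with $N\varphi(N\cdot)$. Since $\Theta$ does not depend on $x_3$, the field $v^N\in Y_1$ solves the same equation as $v$. As $v^N\to v$ pointwise, it suffices to prove $v^N=0$ for each fixed $N$. Bernstein's inequality gives
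\begin{equation}\label{bern}
\norm{\partial_3v^N(t)}_\infty\le N\norm{v^N(t)}_\infty.
\end{equation}

Suppose $v^N\ne0$. Then $m_n=[v^N]_{\infty,1/n}$ is positive for every $n$, because a solution that vanishes on an initial time interval vanishes identically by Gr\"onwall's inequality. Choose $t_n\le1/n$ and $x_n$ with $\sqrt{t_n}\abs{v^N(t_n,x_n)}\ge m_n/2$, and set
\[
v_n=m_n^{-1}(v^N)^{x_n,\sqrt{t_n}},\qquad \Theta_n(t,y)=\alpha\Theta\big(t,y+x_n/\sqrt{t_n}\big).
\]
Then $[v_n]_{\infty,1}\le1$, $\abs{v_n(1,0)}\ge1/2$ and $v_n=L_{\Theta_n}v_n$.

Along a subsequence, $\Theta_n$ converges locally uniformly to a field $\Theta_\infty$ that is either a translate of $\alpha\Theta$ or zero. By Lemma \ref{lem:cpt}(i), a further subsequence of $v_n$ converges to a non-zero $v_\infty\in Y_1$ with $v_\infty=L_{\Theta_\infty}v_\infty$. By \eqref{bern}, $[\partial_3v_n]_{\infty,1}\le N\sqrt{t_n}\to0$. So $v_\infty$ is independent of $x_3$, which contradicts the previous case. \qed

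\subsection{Proof of Proposition \ref{prop:inv}}
We first find $\epsilon_1$ and $C$, depending only on $A$, such that
\begin{equation}\label{below}
[v]_{\infty,T}\le C\,[v-\theta L_Uv]_{\infty,T}
\end{equation}
for all $T$, all $\omega_0\in\D(A,\epsilon_1,T)$, all $\theta\in[0,1]$ and all $v\in Y_T$.

If no such constants exist, there are $\omega_n\in\D(A,1/n,T_n)$, $\theta_n\in[0,1]$ and $v_n\in Y_{T_n}$ with
\[
[v_n]_\infty=1,\qquad v_n=f_n+\theta_nL_{U_n}v_n,\qquad [f_n]_\infty\le1/n.
\]
Choose $(t_n,x_n)$ with $\sqrt{t_n}\abs{v_n(t_n,x_n)}\ge1/2$. Rescale so that this point becomes $(1,0)$, and restrict to times in $(0,1]$. The rescaled data lie in $\D(A,1/n,1)$.

By Lemma \ref{lem:blow} we may assume that $U_n$ converges to an Oseen column $\Theta_*$ and that $\theta_n\to\theta$. By Lemma \ref{lem:cpt}(i), a subsequence of $v_n$ converges locally uniformly to some $v\in Y_1$ with $v=L_{\theta\Theta_*}v$ and $\abs{v(1,0)}\ge1/2$. Since $\theta\Theta_*$ is an Oseen column, this contradicts Proposition \ref{prop:liou}. Thus \eqref{below} holds.

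The operator $L_U$ is bounded on $Y_T$ by \eqref{bil}. By \eqref{below} and the method of continuity in $\theta$, $I-L_U$ is invertible on $Y_T$. Finally, if $f\in X_T$ and $v=(I-L_U)^{-1}f$, then $v=f+L_Uv$, and \eqref{heat}, \eqref{bil} and \eqref{below} give
\[
\norm v_{X_T}\le\norm f_{X_T}+2C_0[U]_4[v]_\infty\le C_1\norm f_{X_T},
\]
with $C_1$ depending only on $A$. \qed

\end{document}
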